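# Global weak solutions of finite elastodynamics for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equations of nonlinear elastodynamics on the torus of dimension $d\ge2$ have global weak solutions for all smooth initial data. The stored energy is frame indifferent and rank-one convex, and it blows up as $\det F\to0$. At every time the deformation is an orientation-preserving homeomorphism. For a class containing compressible neo-Hookean, Mooney–Rivlin and Ogden materials, the energy can be kept arbitrarily close to its initial value for all time. For that class we also obtain a dense set of data with global energy-conserving solutions, and we show that the energy inequality does not give uniqueness.

## 1. Introduction

The motion $y(t,x)$ of a hyperelastic body with stored energy $W$ satisfies
$$y_{tt}=\operatorname{div}S(\nabla y),\qquad S=DW. \tag{1}$$
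Miroshnikov and Tzavaras [MT] record that the existence of global weak solutions is an open problem except in one space dimension. See also Ball's problem list [B].

**Previous results.** Classical solutions exist locally in time [DH], and globally for small data under a null condition [S]. Court and Kunisch [CK] study almost global weak solutions for small data. In one dimension, global weak solutions are due to DiPerna [D].

For large data in three dimensions, Demoulini, Stuart and Tzavaras constructed *measure-valued* solutions for polyconvex energies [DST1] and proved weak–strong uniqueness [DST2]. Their scheme converges to the classical solution while that solution exists [MT]. These three papers assume polynomial growth of $W$. This excludes blow-up as $\det F\to0$, and their deformations need not be injective.

Convex integration has produced nontrivial solutions from zero data in two dimensions under a null condition [MQ]. It has also been applied to incompressible hypoviscous elastodynamics [CL] and to one-dimensional problems [KK, K]. None of these works solves the large-data Cauchy problem for (1) when $d\geq2$.

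**Hypotheses.** Let $d\ge2$, $\mathbb T=\mathbb R^d/\mathbb Z^d$ and $J=\det F$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. A symmetric matrix $R$ has positive and negative parts $R^\pm\ge0$, and we set $|R|_*=\operatorname{tr}R^++\operatorname{tr}R^-$. We assume throughout:

- **(W1)** $W\ge0$ is smooth on $\{\det F>0\}$, frame indifferent and rank-one convex.
- **(W2)** $W(F)\to\infty$ as $\det F\to0$.
- **(W3)** $|S(F)F^T|_*\le C_0(1+W(F))$ for some $C_0\ge1$.

Frame indifference makes $S(F)F^T$ symmetric. Polyconvexity implies rank-one convexity, and (W3) is Ball's stress bound [B]. For the sharp energy statements we also assume that a large dilation produces tension in every direction:

- **(W4)** For each $m>0$, as $|F|\to\infty$ with $\|F^{-1}\|\le m$,
$$W(F)/J\to\infty,\qquad \liminf\ \lambda_{\min}(S(F)F^T)/W(F)>0 .$$

For example, let $d=3$ and $U=(F^TF)^{1/2}$, and consider the polyconvex Ogden energies
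$$W=\sum_i a_i\operatorname{tr}U^{p_i}+\sum_j b_j\operatorname{tr}(\operatorname{cof}U)^{q_j}+c_1J^r-c_2J+c_3h(J)+c_4 .$$
Here $a_i,b_j\ge0$, $p_i,q_j\ge1$, $r>1$ and $c_1,c_3>0$. The function $h$ is $-\log J$ or $J^{-s}$ with $s>0$, and $c_4$ is chosen so that $W\ge0$.

These energies satisfy (W1)–(W3). They satisfy (W4) if $r\ge\max(p_i,q_j)$. Indeed, when $\|F^{-1}\|\le m$, the singular values of $F$ and $\operatorname{cof}F$ are $O(J)$, and the two sums contribute positive semidefinite terms to $SF^T$. In particular, all four hypotheses hold for $a|F|^2+b|\operatorname{cof}F|^2+c_1J^2-c_3\log J+c_4$.

A *configuration* is a smooth map $y:\mathbb R^d\to\mathbb R^d$ with $y(x)-x$ periodic and $\det\nabla y>0$. It is a diffeomorphism, and $\int_{\mathbb T}\det\nabla y=1$. *Smooth data* consist of a configuration $y_0$ and a smooth periodic field $v_0$.

**Definition.** A *global solution* is a continuous map $y$ on $[0,\infty)\times\mathbb R^d$, with $y-x$ periodic, such that:

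- for every $t$, $y(t,\cdot)$ is a homeomorphism and $\det\nabla y(t,\cdot)>0$ a.e.;
- $y_t\in C([0,\infty);L^2)$, and $\nabla y$, $\operatorname{cof}\nabla y$, $\det\nabla y$, $W(\nabla y)$, $S(\nabla y)$ belong to $C([0,\infty);L^1)$;
- equation (1) holds in distributions.

Its energy $E(t)=\int_{\mathbb T}\big(\frac12|y_t|^2+W(\nabla y)\big)dx$ is continuous, and its initial data are attained strongly. We write $E_0$ for the energy of the data.

**Theorem 1.** *Assume (W1)–(W3). All smooth data have infinitely many global solutions with $\sup_tE(t)<\infty$.*

**Theorem 2.** *Assume (W1)–(W4). For all smooth data and all $\varepsilon,\tau>0$ there is a global solution with $E_0\le E(t)\le E_0+\varepsilon$ for every $t\ge0$, and with $E$ constant on $[\tau,\infty)$.*

**Theorem 3.** *Assume (W1)–(W4). Given smooth data $(y_0,v_0)$, there are data $(y_0^j,v_0^j)$ with*
$$y^j_0\to y_0\ \text{uniformly},\qquad v_0^j\to v_0\ \text{in }L^2,\qquad (\nabla y_0^j,W(\nabla y_0^j))\to(\nabla y_0,W(\nabla y_0))\ \text{in }L^1,$$
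*each of which has uncountably many global solutions with nonincreasing energy. One of these solutions conserves energy.*

Theorems 1 and 2 can be applied at any time in the life span of a classical solution. They therefore continue that solution, from any such time, past the time of shock formation.

**What is not claimed.** We do not prove the local entropy inequality, and the energy flux of our solutions need not be integrable. Whether $\varepsilon=0$ is possible for all data remains open. We do not identify our solutions with limits of the scheme of [DST1].

**Method.** We use convex integration [G, DS1]. Theorems 1 and 3 have counterparts for the Euler equations [W, SW, CVY, BM], and admissible solutions of the incompressible equations are now known for all data [DW]. Those constructions do not control the gradient of a flow map, which is the quantity on which the stress in (1) depends. We need three new ingredients.

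1. The blow-up (W2) allows thin, fast, highly compressed layers, and these cancel compressive stress errors.
2. Under (W4), thin dilated films cancel tensile errors.
3. A friction acting on the *maximum* strain rate gives global smooth approximate solutions with small error.

The use of rare large oscillations is related to staircase laminates [CFM]. Symmetric stress errors also appear in [MQ], and cancellation of an extreme eigenvalue appears in [DW].

## 2. Subsolutions

Let $\sigma(F)=S(F)F^T/J$ be the Cauchy stress, so that $S=\sigma\operatorname{cof}F$. A *state* is a triple $z=(F,v,T)$ with $\det F>0$, $v\in\mathbb R^d$ and $T$ symmetric. Its *defect* is $R=T-\sigma(F)$.

A *motion* is a smooth time-dependent configuration. A *subsolution* is a motion $y$ together with a smooth periodic symmetric field $T$ such that
$$y_{tt}=\operatorname{div}(T\operatorname{cof}\nabla y). \tag{2}$$
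Its state is $(\nabla y,y_t,T)$. Since $\operatorname{div}\operatorname{cof}\nabla y=0$, adding $\pi(t)I$ to $T$ preserves (2).

For a periodic field $g$, put
$$\mathcal Rg=\nabla w+\nabla w^T-(\operatorname{div}w)I,\qquad w=\Delta^{-1}\Big(g-\int g\Big).$$
Then $\mathcal Rg$ is symmetric and $\operatorname{div}\mathcal Rg=g-\int g$. The operator $\mathcal R$ maps $L^p$ to $W^{1,p}$ for $1<p<\infty$. Hence it sends weak-$*$ null sequences in $L^\infty$ to uniformly null sequences.

For a configuration $y$, put $\mathcal R_yf=(\mathcal R[(f/J)\circ y^{-1}])\circ y$. The Piola identity gives
$$\operatorname{div}(\mathcal R_yf\,\operatorname{cof}\nabla y)=f\qquad\text{if }\int f\,dx=0 .$$
Thus every motion with $\int y_{tt}\,dx=0$ is a subsolution, with defect
$$R[y]=\mathcal R_y\big(y_{tt}-\operatorname{div}S(\nabla y)\big). \tag{3}$$

We treat two cases together. In each, $\mathcal U$ is an open set of states.

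- **Case I.** $\mathcal U$ consists of the states with $R$ negative definite, and $A\equiv1$.
- **Case II.** (W4) holds and $\mathcal U$ consists of all states. Fix a continuous nonincreasing $\gamma(m)\in(0,1]$ such that the lower limit in (W4) exceeds $2\gamma(m)$. Put $A(m)=4C_0/\gamma(m)$.

Define the following continuous functions of the state:
$$\Gamma=J\big(\operatorname{tr}R^-+A(\|F^{-1}\|)\operatorname{tr}R^+\big),\qquad G=(1+\|F^{-1}\|)\Gamma,$$
$$\eta=\tfrac12|v|^2+W(F),\qquad \eta^+=\eta+\tfrac12\Gamma,\qquad \eta^-=\eta-\tfrac12J\operatorname{tr}R,$$
$$\Xi=(v,F,\operatorname{cof}F,J),\qquad \Theta=(|v|v,W(F),S(F)).$$
The norms of $\Xi$ and $\Theta$ are the sums of the norms of their entries. We have
$$\eta^-\le\eta^+,\qquad |\eta^\pm-\eta|\le G,\qquad |R\operatorname{cof}F|\le G. \tag{4}$$
For a subsolution we write $E^\pm(t)=\int\eta^\pm dx$.

Finally, for two states $z,z'$, with primes denoting values at $z'$, put
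$$\psi_1=|\Xi'-\Xi|,\qquad \psi_2=(\eta^+)'-\eta^+,\qquad \psi_3=\eta^--(\eta^-)',$$
$$\psi_4=|\Theta'-\Theta|+4d(G'-G),\qquad \psi_5=G'-\big(1-\tfrac1{4d}\big)G .$$
Note that $\psi_i(z,z)=0$ for $i\le4$.

## 3. Waves that reduce the defect

Fix $z=(F,v,T)\in\mathcal U$. For a unit vector $n$ and $\lambda\ge0$, let $\mathcal L$ be the linear space of pairs $\zeta=(b,Z)$ with $b\in\mathbb R^d$, $Z$ symmetric and $Zn=\lambda b$. When $1+b\cdot n>0$, put
$$F_b=(I+b\otimes n)F,\qquad z\oplus\zeta=\Big(F_b,\ v-\sqrt{\lambda J}\,b,\ T+\frac{Z+\lambda b\otimes b}{1+b\cdot n}\Big).$$
If $T'$ denotes the last entry, then
$$T'\operatorname{cof}F_b=T\operatorname{cof}F_b+Z\operatorname{cof}F, \tag{5}$$
as one checks by multiplying on the right by $F_b^T$.

Let $\Omega=\{\zeta\in\mathcal L:1+b\cdot n>0,\ z\oplus\zeta\in\mathcal U\}$, an open neighbourhood of $0$. A *wave at $z$* is a choice of $n$ and $\lambda$ together with a smooth map $\zeta:[0,1]\times\mathbb R/\mathbb Z\to\Omega$ such that
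$$\zeta(0,\cdot)=0,\qquad \int\zeta(r,s)\,ds=0\quad\text{for every }r.$$

**Lemma 4.** *For every $z\in\mathcal U$ and $\delta>0$ there is a wave at $z$ with $\int\psi_i(z,z\oplus\zeta(1,s))\,ds<\delta$ for $i=1,\dots,5$.*

*Proof.* If $R=0$, take $\zeta=0$. Assume $R\ne0$.

**Step 1: reduction to two states.** A *splitting* consists of $n$, $\lambda$, $\theta\in(0,1)$ and $\zeta_1\in\Omega$ with two properties:

- $\zeta_1$ can be joined to $0$ by a path in $\Omega$;
- the segment from $0$ to $\zeta_0=-\frac{\theta}{1-\theta}\zeta_1$ lies in $\Omega$.

Write $z_i=z\oplus\zeta_i$ and $\langle f\rangle=\theta f(z_1)+(1-\theta)f(z_0)$.

Every splitting can be approximated by waves. Take a smooth path $\omega:[0,1]\to\Omega$ from $0$ to $\zeta_1$. Take a smooth $g:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $|s|\le\frac12$ and $h>0$, put
$$l=\frac{r\theta^2/4-s^2}{h},\qquad \zeta(r,s)=\omega(g(l-1))-(1-g(l))\,m(r),$$
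where $m(r)\in\mathcal L$ is determined by $\int\zeta\,ds=0$. This map extends smoothly and periodically in $s$, and it vanishes for $r=0$.

As $h\to0$, $m(r)\to\frac{\theta\sqrt r}{1-\theta\sqrt r}\zeta_1$ uniformly. At each point, at most one of the two terms of $\zeta$ is nonzero. So for small $h$, $\zeta$ takes values in a fixed compact subset of $\Omega$. Moreover, the distribution of $\zeta(1,\cdot)$ tends to $\theta\delta_{\zeta_1}+(1-\theta)\delta_{\zeta_0}$.

It therefore suffices to find a sequence of splittings with
$$\begin{gathered}\langle|\Xi-\Xi(z)|\rangle\to0,\qquad \limsup\langle\eta^+\rangle\le\eta^+(z),\qquad \liminf\langle\eta^-\rangle\ge\eta^-(z),\\ \limsup\langle|\Theta-\Theta(z)|\rangle\le G(z),\qquad \limsup\langle G\rangle\le\big(1-\tfrac1{4d}\big)G(z).\end{gathered} \tag{6}$$
Below, the subscript $1$ refers to $z_1$, and $A$ and $\gamma$ are evaluated at $\|F^{-1}\|$.

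**Step 2: compressed layers.** Suppose $\operatorname{tr}R^-\ge A\operatorname{tr}R^+$, as is always true in Case I. Let $-\mu$ be the least eigenvalue of $R$, with unit eigenvector $n$. Then $\Gamma/(2d)\le J\mu\le\Gamma$.

By (W1), the function $w(a)=W(F_a)/J$ is convex on $\{1+a\cdot n>0\}$. Its gradient is $\nabla w(a)=\sigma(F_a)n$. Write $a'=a-(a\cdot n)n$. For $\Lambda>0$, let $b$ minimize
$$\Lambda^{-1}w(a)+(1+a\cdot n)+\tfrac12|a'|^2 .$$
A minimizer exists by (W2). The three terms are nonnegative, and the minimum tends to $0$ as $\Lambda\to\infty$. Hence
$$b\to-n,\qquad w(b)/\Lambda\to0,\qquad \nabla w(b)=-\Lambda(n+b'). \tag{7}$$

Fix $\kappa\in(0,1]$. Put $\lambda=(1+\kappa)\Lambda$ and $q(a)=Tn+\lambda a-\nabla w(a)$. Where $q(a)\cdot n<0$, define
$$R(a)=\frac{q(a)\otimes q(a)}{q(a)\cdot n}-(I-n\otimes n),$$
$$Z(a)=(1+a\cdot n)\big(\sigma(F_a)+R(a)-T\big)-\lambda a\otimes a .$$
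The matrix $R(a)$ is negative definite and $R(a)n=q(a)$. It follows that $(a,Z(a))\in\Omega$ and that $z\oplus(a,Z(a))$ has defect $R(a)$.

We claim that, for large $\Lambda$, the inequality $q\cdot n<0$ holds on the polygonal path with vertices $0$, $-n/2$, $b'-n/2$, $b$. Put $s_0=(1+\kappa/2)^{-1}$.

- On an initial piece of the path, independent of $\Lambda$, it holds because $q(0)\cdot n=-\mu$ and $a\cdot n\le0$.
- On the rest of the part where $a\cdot n\ge-s_0$, the gradient $\nabla w$ is bounded and $\lambda a\cdot n\to-\infty$ uniformly.
- Where $a\cdot n\le-s_0$, convexity gives $\partial_nw(a)\ge\partial_nw(b)=-\Lambda$. Thus $q\cdot n\le|T|-((1+\kappa)s_0-1)\Lambda<0$.

The segment from $0$ to $(0,Z(0))$ also lies in $\Omega$, since its defects are convex combinations of $R$ and $R(0)$. So $\zeta_1=(b,Z(b))$ is joined to $0$ in $\Omega$.

By (7), $q(b)/\Lambda\to-\kappa n$, and so $R(b)/\Lambda\to-\kappa\,n\otimes n$. Now let $\kappa\to0$, with $\Lambda\to\infty$ sufficiently fast. We obtain a sequence with
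$$\lambda\to\infty,\qquad b\to-n,\qquad W(F_1)=o(\lambda),\qquad R_1=o(\lambda).$$
By (W3), $(1+b\cdot n)\sigma(F_1)=S(F_1)F_1^T/J=o(\lambda)$. Therefore $Z(b)/\lambda\to-n\otimes n$.

Choose $\theta=\mu/(2\lambda)$. Uniformly for $s\in[0,1]$,
$$z\oplus s\zeta_0\to\big(F,\ v,\ T+\tfrac{s\mu}2\,n\otimes n\big)\in\mathcal U .$$
So we eventually have splittings.

The matrices $F_1$ are bounded, and hence so is $J_1\|F_1^{-1}\|=\|\operatorname{cof}F_1\|$. Consequently
$$\theta G_1\to0,\qquad \theta|\Xi_1|\to0,\qquad \theta W(F_1)\to0,\qquad \theta|v_1|^2\to J\mu/2 .$$
By (5), $\theta S(F_1)\to-\frac\mu2(n\otimes n)\operatorname{cof}F$. It follows that
$$\langle\eta^\pm\rangle\to\eta^\pm(z),\qquad \langle G\rangle\to(1+\|F^{-1}\|)(\Gamma-J\mu/2),$$
$$\limsup\langle|\Theta-\Theta(z)|\rangle\le(1+\|F^{-1}\|)J\mu/2 .$$
This proves (6).

**Step 3: dilated films.** Suppose $A\operatorname{tr}R^+>\operatorname{tr}R^-$. Then we are in Case II, and $\Omega$ is convex. Let $\mu$ be the largest eigenvalue of $R$, with unit eigenvector $n_*$. Put $c_*=\mu J/\gamma$, so that
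$$\Gamma/(2d)\le AJ\mu=4C_0c_*\le\Gamma .$$
Choose a unit vector $n\perp n_*$. For $s\to\infty$, take
$$\lambda=0,\qquad b=sn,\qquad Z=\gamma\frac{W(F_1)}{J}\,n_*\otimes n_*,\qquad \theta=\frac{c_*}{W(F_1)} .$$

We have $J_1=(1+s)J$ and $\|F_1^{-1}\|\le\|F^{-1}\|$. By (W4), $W(F_1)/J_1\to\infty$, and eventually
$$R_1\le T-\gamma\frac{W(F_1)}{J_1}I<0 .$$
Also $\theta s\to0$. Thus we eventually have splittings, $\theta|\Xi_1|\to0$, and $z_0\to(F,v,T-\mu\,n_*\otimes n_*)$.

By (W3),
$$\limsup\theta\Gamma_1=\limsup\theta J_1\operatorname{tr}(\sigma(F_1)-T_1)\le C_0c_*,\qquad \limsup\theta|S(F_1)|\le C_0c_*\|F^{-1}\| .$$
Hence
$$\langle\eta\rangle\to\eta+c_*,\qquad \limsup\langle\Gamma\rangle\le\Gamma-3C_0c_*,\qquad \limsup\langle J\operatorname{tr}R\rangle\le J\operatorname{tr}R,$$
$$\limsup\langle|\Theta-\Theta(z)|\rangle\le c_*(1+C_0\|F^{-1}\|).$$
Together with $\|F_1^{-1}\|\le\|F^{-1}\|$, these estimates give (6). ∎

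## 4. From subsolutions to solutions

**Lemma 5.** *Let $\mathcal I\subset\operatorname{int}\mathcal I'$ be compact time intervals and let $\delta>0$. Let $(y,T)$ be a subsolution on $\mathcal I'$ whose state $z$ lies in $\mathcal U$. There is a subsolution $(y',T')$ with state $z'$ in $\mathcal U$, equal to $(y,T)$ near the ends of $\mathcal I'$, such that $|y'-y|\le\delta$ and*
$$\int\psi_i(z,z')\,dx\le\delta\quad(t\in \mathcal I',\ i\le4),\qquad \int\psi_5(z,z')\,dx\le\delta\quad(t\in \mathcal I).$$

*Proof.* **Local model.** Write $p=(t,x)$. For $p_*\in \mathcal I\times\mathbb T$, take the wave $(b,Z)(r,s)$ given by Lemma 4 at $z(p_*)$, with tolerance $\delta/2$. Put
$$\xi=F(p_*)^Tn,\qquad c=\sqrt{\lambda J(p_*)},\qquad \phi=\xi\cdot x-ct,\qquad \nu(p)=\operatorname{cof}F(p)\,\xi\ne0 .$$
Let $\hat Z(p,r,s)$ be the orthogonal projection of $Z(r,s)$ onto the affine space of symmetric matrices satisfying $\hat Z\nu(p)=c^2b(r,s)$. It is smooth in $p$, linear in $(b,Z)$, and equal to $Z$ at $p_*$. Define $\hat z(p,r,s)=(\hat F,\hat v,\hat T)$ by
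$$\hat F=F+b\otimes\xi,\qquad \hat v=v-cb,\qquad \hat T=T+\frac{J\hat Z+c^2b\otimes b}{\det\hat F}.$$
As in (5),
$$(\hat T-T)\operatorname{cof}\hat F=\hat Z\operatorname{cof}F. \tag{8}$$

We have $\hat z(p_*,r,s)=z(p_*)\oplus\zeta(r,s)$ and $\hat z(p,0,s)=z(p)$. So on a small closed ball about $p_*$, contained in $\operatorname{int}\mathcal I'\times\mathbb T$, the values of $\hat z$ lie in a compact subset of $\mathcal U$, and
$$\int\psi_i(z(p),\hat z(p,1,s))\,ds<\delta/2\qquad(i=1,\dots,5).$$

**Localization.** Cover $\mathcal I\times\mathbb T$ by the interiors $B_j$ of finitely many such balls. Choose cutoffs $0\le\chi_j\le1$ compactly supported in the disjoint sets $B_j\setminus\bigcup_{i<j}\overline{B_i}$. We require $\chi_j=1$ at the points of its set whose distance from all the spheres $\partial B_i$ exceeds $h$.

The time slices of the $h$-neighbourhood of these spheres have measure tending to $0$ as $h\to0$, uniformly in $t$. The functions $\psi_i(z,\hat z)$ are bounded independently of $h$.

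Use $r=\chi_j(p)$ on the support of $\chi_j$, and put $\hat z=z$ elsewhere. For small $h$ we then have
$$\iint\psi_i(z,\hat z)\,ds\,dx\le\tfrac34\delta \tag{9}$$
for the required $i$ and $t$. Fix such an $h$. Since the supports are disjoint, we drop the index $j$.

**Oscillation.** We use the standard averaging fact: because $\xi\ne0$, substituting $s=k\phi$ in a continuous $s$-periodic function and integrating in $x$ gives the integral of its $s$-average as $k\to\infty$, uniformly in $t$.

Let $H(r,s)=\int_0^sb(r,s')\,ds'$, which is periodic in $s$, and put
$$\tilde y_k=y+k^{-1}H(\chi,k\phi).$$
Evaluate all hatted quantities at $(p,\chi,k\phi)$. Then $F_k=\nabla\tilde y_k=\hat F+O(1/k)$ and $\partial_t\tilde y_k=\hat v+O(1/k)$. By (2) and (8), the residual $f_k=\partial_t^2\tilde y_k-\operatorname{div}(\hat T\operatorname{cof}F_k)$ equals
$$\big[\partial_t^2(\tilde y_k-y)-\operatorname{div}(\hat Z\operatorname{cof}F)\big]-\operatorname{div}\big[T(\operatorname{cof}F_k-\operatorname{cof}F)\big]-\operatorname{div}\big[(\hat T-T)(\operatorname{cof}F_k-\operatorname{cof}\hat F)\big].$$
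Each of these three terms has the form $f(p,k\phi)+O(1/k)$ with $\int f\,ds=0$.

- In the first, the part of order $k$ is $k\,\partial_s(c^2b-\hat Z\nu)=0$. The part of order one is linear in $b$, $\hat Z$ and their $(p,r)$-derivatives, which all have mean zero.
- In the second, the Piola identity puts the derivative on $T$. The difference $\operatorname{cof}\hat F-\operatorname{cof}F$ is linear in $b$, because $b\otimes\xi$ has rank at most one.
- The third is the divergence of $k^{-1}Q(p,k\phi,1/k)$, with $Q$ smooth and periodic in $s$. Its leading part $\partial_sQ(p,s,0)\xi$ has mean zero.

**Correction.** Let $m_k(t)=\int(\tilde y_k-y)\,dx$. Then $m_k''=\int f_k\,dx$, so $m_k\to0$ in $C^2$. Put
$$y_k=\tilde y_k-m_k,\qquad T_k=\hat T+\mathcal R_{y_k}(f_k-m_k'').$$
For large $k$ this is a subsolution.

The fields $((f_k-m_k'')/\det F_k)\circ y_k^{-1}$ are bounded. Their pairing with a smooth function $\varphi$ is $\int(f_k-m_k'')\varphi(y_k)\,dx$. This tends to zero uniformly in $t$, since $y_k\to y$ uniformly. By the compactness property of $\mathcal R$, we get $T_k-\hat T\to0$ uniformly in $(t,x)$.

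Thus the new state differs from $\hat z$ by $o(1)$ uniformly, and it lies in $\mathcal U$ for large $k$. Averaging and (9) finish the proof. ∎

**Proposition 6.** *Let $(\bar y,\bar T)$ be a subsolution on $[0,\infty)$ with zero defect at $t=0$ and state in $\mathcal U$ for $t>0$. Let $e$ be continuous, with $e(0)=\bar E(0)$ and $e>\bar E^+$ on $(0,\infty)$. For every $\delta>0$ there is a global solution with the same initial data such that $E(t)=e(t)$ and*
$$\|y(t)-\bar y(t)\|_\infty+\|\Xi(t)-\bar\Xi(t)\|_1\le\delta\qquad\text{for all }t .$$
*For any family of such functions $e$ that agree on $[0,2\tau]$, the solutions can be chosen to agree on $[0,\tau]$.*

*Proof.* Fix $\tau>0$. For $j\ge1$ put
$$\mathcal I_{2j-1}=[\tau/j,\ \tau+2^{-j}\tau],\qquad \mathcal I_{2j}=[\tau+2^{-j}\tau,\ 2\tau+j].$$
Enlarge both intervals by $2^{-j-3}\tau$ at each end to obtain $\mathcal I'_{2j-1}$ and $\mathcal I'_{2j}$. Every $t>0$ belongs to infinitely many $\mathcal I_k$.

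Starting from $(y_1,T_1)=(\bar y,\bar T)$, we construct subsolutions with state in $\mathcal U$ and $E_k^+<e$ for $t>0$. We write $G_k(t)$ for the spatial integral of $G$.

Choose a smooth $\pi_k(t)\ge0$, supported in $\operatorname{int}\mathcal I_k'$, with
$$\tfrac d2\pi_k\le\tfrac23(e-E_k^+)\ \text{ everywhere},\qquad \tfrac d2\pi_k\ge\tfrac13(e-E_k^+)\ \text{ on }\mathcal I_k .$$
Replace $T_k$ by $T_k-\pi_kI$. The state stays in $\mathcal U$. This replacement increases $E^-_k$ by exactly $\frac d2\pi_k$, and $E_k^+$ by at most that amount. It increases $G_k$ by at most $d\pi_k(1+\int\|\operatorname{cof}F_k\|)$.

Now apply Lemma 5 on $\mathcal I_k\subset \mathcal I_k'$ to obtain $(y_{k+1},T_{k+1})$. Take the tolerance $\delta_k\le2^{-k-1}\delta$ so small that $E_{k+1}^+<e$ for $t>0$ and $|y_{k+1}^{-1}-y_k^{-1}|\le2^{-k}$. The latter is possible because $y_k^{-1}$ is Lipschitz uniformly on $\mathcal I_k'$.

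The sequences $y_k$ and $y_k^{-1}$ converge uniformly, and $\Xi_k$ converges in $L^1$ uniformly in time. In particular, there is a continuous $B(t)$ with $d(1+\int\|\operatorname{cof}F_k\|)\le B$ for all $k$. We have
$$E_{k+1}^-\ge E_k^-+\tfrac d2\pi_k-\delta_k, \tag{10}$$
$$\|\Theta_{k+1}-\Theta_k\|_1+4dG_{k+1}\le4d(G_k+B\pi_k)+\delta_k, \tag{11}$$
$$G_{k+1}\le\big(1-\tfrac1{4d}\big)(G_k+B\pi_k)+\delta_k\quad\text{on }\mathcal I_k. \tag{12}$$
Since $E_k^-\le e$, summing (10) and (11) gives
$$\sum_{k\ge m}\|\Theta_{k+1}-\Theta_k\|_1+\sup_{k\ge m}G_k\le C(1+B)\Big(G_m+e-E_m^-+\sum_{k\ge m}\delta_k\Big). \tag{13}$$

Fix $t>0$. By (10), $\sum\pi_k(t)<\infty$. By (10) and (11), $E_k^-(t)$ and $G_k(t)$ are monotone up to summable errors, so they converge. Along the indices with $t\in \mathcal I_k$, (12) forces $G_k(t)\to0$, and the choice of $\pi_k$ forces $E_k^+(t)\to e(t)$. By (4), $E_k^-(t)\to e(t)$ as well.

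So the right side of (13) tends to zero at every $t>0$, and trivially at $t=0$. It is continuous in $t$, while the left side decreases in $m$. By compactness, the left side tends to zero locally uniformly on $[0,\infty)$.

Thus $\Theta_k$ converges in $C_{\rm loc}([0,\infty);L^1)$. Since $|v-v'|^2\le2\big||v|v-|v'|v'\big|$, the velocities converge in $C_{\rm loc}([0,\infty);L^2)$. The limit $y(t,\cdot)$ is a homeomorphism.

For each $t$, along a subsequence, $F_k\to\nabla y$ a.e. and $W(F_k)$ has a finite limit a.e. By (W2), $\det\nabla y>0$ a.e. The limits of $W(F_k)$ and $S(F_k)$ are therefore $W(\nabla y)$ and $S(\nabla y)$, and likewise for the minors. By (4), equation (2) passes to the limit and gives (1), and $E=e$.

For the last assertion, note that step $k$ uses and changes only the restrictions to $\mathcal I_k'$. Suppose that before step $2j-1$ all members of the family agree up to time $\tau+\frac32 2^{-j}\tau$. We perform that step identically for all of them. Step $2j$ changes nothing before $\tau+\frac78 2^{-j}\tau$, which exceeds $\tau+\frac32 2^{-j-1}\tau$. By induction, all iterates agree on $[0,\tau]$. ∎

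**Proof of Theorem 1.** Let $\bar v=\int v_0$ and
$$\bar y=y_0+t\bar v+\chi(t)\Big(t(v_0-\bar v)+\tfrac12t^2\operatorname{div}S(\nabla y_0)\Big),$$
where $0\le\chi\le1$ is smooth and equals $1$ near $0$. If the support of $\chi$ is short enough, $\bar y$ is a motion.

The defect $R[\bar y]$ in (3) vanishes at $t=0$. It is independent of $t$ for large $t$, because $\mathcal R$ commutes with translations. For large $C$, the defect $R[\bar y]-C\tanh(t)I$ is therefore negative definite for $t>0$, and the corresponding $\bar E^+$ is bounded. Apply Proposition 6 in Case I with $e=\bar E^++s\tanh t$. Different values of $s>0$ give different solutions. ∎

## 5. Global subsolutions with small defect

For a motion $y$, introduce the Eulerian fields
$$u=y_t\circ y^{-1},\qquad \rho=J^{-1}\circ y^{-1},\qquad \Sigma=\sigma(F)\circ y^{-1}.$$
Let $Du$ be the symmetric gradient of $u$, and put
$$M_\pm=\max_{\mathbb T}\lambda_{\max}(\pm Du)\ge0,\qquad M=\max(M_+,M_-).$$
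In this section, $L^1$ norms of symmetric fields use $|\cdot|_*$. Since $F_t=(\nabla u\circ y)F$, we have
$$\|F(t)\|\le\|F(t_0)\|\exp\int_{t_0}^tM_+,\qquad \|F^{-1}(t)\|\le\|F^{-1}(t_0)\|\exp\int_{t_0}^tM_-. \tag{14}$$

The Korn and Sobolev inequalities give $\|\nabla u\|_2\le CM$ and $\|u\|_\infty\le C(\|u\|_2+M)$. We also need
$$\|u\cdot\nabla u\|_2\le CM\|u\|_2. \tag{15}$$
To prove it, put $g=u\cdot\nabla u$ and $g^*=\frac12\nabla|u|^2$, so that $g+g^*=2(Du)u$. We have $\operatorname{div}g\le|Du|^2+u\cdot\nabla\operatorname{div}u$. Hence
$$-2\int g\cdot g^*=\int|u|^2\operatorname{div}g\le\int|u|^2|Du|^2-\int\big(|u|^2\operatorname{div}u+2u\cdot(Du)u\big)\operatorname{div}u\le CM^2\|u\|_2^2 .$$
Now (15) follows from $\|g\|_2^2\le\|g+g^*\|_2^2-2\int g\cdot g^*$.

**Lemma 7.** *Let $0<\beta\le\alpha\le1$ and $L\ge1$, and put $\mathcal D=\alpha M_-+\beta M_+$. There is $\ell=\ell(L,\beta)\in(0,1]$ with the following property.*

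*Take smooth data at time $t_0$ with $\|F^{\pm1}\|\le L$ and with $u$ a trigonometric polynomial. Let $\delta\in(0,1]$. Then there is a subsolution with these data on an interval $[t_0,t_1]$, where $t_0<t_1\le t_0+1$, such that $u(t_1)$ is a trigonometric polynomial and:*

*(a) $E'\le-\frac12\mathcal D+\delta$;*

*(b) $\int J\operatorname{tr}R^-dx\le2\alpha$ and $\int J\operatorname{tr}R^+dx\le2\beta$ at every time;*

*(c) either $t_1=t_0+1$ or $\int_{t_0}^{t_1}M\,dt=\ell$.*

The essential point is that $\ell$ does not depend on higher derivatives of the data.

*Proof.* Take $t_0=0$.

**Step 1: smoothing the stress.** Consider any motion starting from $y(0)$, for as long as $\int_0^tM\le\ell\le1$. By (14), $\|F^{\pm1}\|\le3L$. So $\rho$ is bounded above and below, and Korn's inequality gives $\int|F(t)-F(0)|\,dx\le C_L\ell$.

Choose $\ell$ so that $\Sigma$ is within $\beta/16$ of $\sigma(F(0))\circ y(t)^{-1}$ in $L^1$. The latter field has a Lipschitz bound depending only on $y(0)$ and $L$. Let $K_m$ be the product Fejér kernel. We can therefore fix $m$, depending on $y(0)$ but not on the motion, such that
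$$\|\Sigma-\Sigma_m\|_1\le\beta/4,\qquad \Sigma_m=K_m*\Sigma. \tag{16}$$

**Step 2: friction.** Let $V_N$ be the space of vector trigonometric polynomials of degree less than $N$ in each variable. Take $N$ large, so that $u(0)\in V_N$. With $q=(\log N)^2$, put
$$\Phi_\pm(u)=\frac1q\log\Big(\frac1d\int\operatorname{tr}e^{\pm qDu}\Big),\qquad \Phi=\alpha\Phi_-+\beta\Phi_+ .$$
The function $\Phi$ is smooth on $V_N$. It is convex, by Hölder's inequality and the convexity of $\log\operatorname{tr}\exp$. Also $\Phi(0)=0$, and $\Phi\ge0$ by Jensen's inequality. Its derivative is
$$\Phi'(u)\varphi=\int P:D\varphi,\qquad P=\beta P_+-\alpha P_-,\qquad P_\pm=\frac{e^{\pm qDu}}{\int\operatorname{tr}e^{\pm qDu}} .$$
Note that $P_\pm\ge0$ and $\int\operatorname{tr}P_\pm=1$.

By Bernstein's inequality, $Du$ has Lipschitz constant at most $CNM$. Restricting the integral in $\Phi_\pm$ to a ball of radius $N^{-2}$ about a maximum point gives $\Phi_\pm\ge M_\pm-CM/N-C/\log N$. Since $\beta M\le\mathcal D$, for large $N$ we get
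$$\tfrac34\mathcal D-\delta\le\Phi\le\mathcal D\qquad\text{on }V_N. \tag{17}$$

We solve the following Eulerian Galerkin system, of the type used for compressible fluids [FNP]:
$$y_t=u\circ y,\qquad \int\rho(u_t+u\cdot\nabla u)\cdot\varphi+\int(\Sigma_m+P):D\varphi=0\quad\text{for all }\varphi\in V_N. \tag{18}$$
Write the inertial term as an integral in $x$, and use
$$\Sigma_m=\int K_m(\cdot-y(t,x))\,S(F)F^T\,dx. \tag{19}$$
Then (18) is a smooth ordinary differential equation for $(y-\mathrm{id},u)$ in an open subset of $C^1\times V_N$. Its solution is smooth in $x$, because $y$ is transported by a smooth field.

Testing with $u$, and using $\Phi'(u)u\ge\Phi(u)$, (16) and (17), we find
$$E'=\int(\Sigma-\Sigma_m):Du-\Phi'(u)u\le\tfrac\beta4M-\Phi\le-\tfrac12\mathcal D+\delta .$$
This is (a). Together with (14), it shows that the solution exists up to the first time $t_1$ at which (c) holds.

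**Step 3: the acceleration.** From now on, constants may depend on everything except $N$. Put $X=\int\rho|u_t|^2$ and $g=u\cdot\nabla u$.

Test (18) with $u_t$. Using (15), (19), the energy bound and $M\le C(1+\Phi)$, we obtain
$$\tfrac12X+\tfrac{d}{dt}\Phi\le C(1+M^2)\le C(1+M)(1+\Phi).$$
Since $\int_0^{t_1}(1+M)\le2$, Gronwall's inequality yields
$$M+\|u\|_\infty+\|\nabla u\|_2+\|g\|_2\le C,\qquad \int_0^{t_1}X\le C. \tag{20}$$
By (19) and (20), $\|\partial_t\operatorname{div}\Sigma_m\|_2\le C$.

Next differentiate (18) in time and test with $u_t$. Using $\rho_t=-\operatorname{div}(\rho u)$ and $\Phi''\ge0$, we get
$$\tfrac12X'\le-\int\rho\,g_t\cdot u_t-\int\rho\,u\cdot\nabla\big(\tfrac12|u_t|^2+g\cdot u_t\big)+\int\partial_t\operatorname{div}\Sigma_m\cdot u_t .$$
Here $u,u_t\in V_N$ and $g\in V_{2N}$. Bernstein's inequality and (20) give
$$\|g_t\|_2+\|\nabla u_t\|_2\le CN\|u_t\|_2,\qquad \|\nabla g\|_2\le CN.$$
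Thus $X'\le CN(1+X)$. Integrating and using (20) gives $X\le X(0)+CN$.

The field $u(0)$ does not depend on $N$. At time zero we therefore have $|\nabla e^{\pm qDu}|\le Cqe^{qM_\pm}$ and $\int\operatorname{tr}e^{\pm qDu}\ge C^{-1}q^{-d}e^{qM_\pm}$. So $|\operatorname{div}P|\le Cq^{d+1}$ at time zero, and (18) gives $X(0)\le Cq^{2d+2}\le CN$. We conclude that
$$f=\rho(u_t+u\cdot\nabla u)\quad\text{satisfies}\quad \sup_t\|f\|_2\le C\sqrt N .$$

**Step 4: the defect.** Equation (18) implies $K_N*f=\operatorname{div}K_N*(\Sigma_m+P)$. Hence $f=\operatorname{div}(\Sigma+\tilde R)$, where
$$\tilde R=K_N*P+(K_N*\Sigma_m-\Sigma)+\mathcal R(f-K_N*f).$$
By the Piola identity, $y$ is a subsolution with defect $\tilde R\circ y$.

Since $|1-\hat K_N(k)|\le d|k|/N$, the last term of $\tilde R$ is $O(N^{-1/2})$ in $L^2$. Also $K_N*\Sigma_m-\Sigma_m\to0$ uniformly. By (16), the last two terms together have $L^1$ norm at most $\beta$ for large $N$. Convolution with $K_N$ preserves positivity and integrals, so the subadditivity of $R\mapsto\operatorname{tr}R^\pm$ gives (b). ∎

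**Proposition 8.** *In Case II, for all smooth data and $\epsilon\in(0,1]$, there is a subsolution on $[0,\infty)$ with these data, with zero defect at $t=0$, and with $E^+\le E_0+5\epsilon$.*

*Proof.* **Initial interval.** Start with $y=y_0+tv_0+\frac12t^2\operatorname{div}S(\nabla y_0)$ and the defect (3), which vanishes at $t=0$. Then $E^+<E_0+\epsilon$ on a short interval $[0,t_0]$.

Add $a(t)w(x)$ to $y$, where $a$ is smooth, vanishes near $0$, and satisfies $a(t_0)=0$ and $a'(t_0)=1$. We can choose $w$ of mean zero and arbitrarily small in $C^2$ so that the new $u(t_0)$ is a trigonometric polynomial. Indeed, it suffices to approximate the old $u(t_0)$ and adjust by a constant. For small $w$, the bound on $E^+$ persists, with the defect again given by (3). Choose $L_0\ge1$ with $\|F^{\pm1}(t_0)\|\le L_0$.

**Continuation.** Define, in this order,
$$D_0=2(E_0+2),\qquad \alpha=\epsilon,\qquad L_1=L_0e^{D_0/\alpha},\qquad \beta=\epsilon/A(L_1),\qquad L=L_0e^{D_0/\beta}.$$
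Apply Lemma 7 repeatedly, with $\delta=2^{-j}\epsilon$ in the $j$th application. By (a), on the union of the intervals constructed,
$$E\le E_0+2\epsilon,\qquad \int\mathcal D\,dt\le D_0 .$$
By (14), $\|F^{-1}\|\le L_1\le L$ and $\|F\|\le L$. So the lemma can always be applied again, with the same $\ell$.

Each interval of length less than one contributes at least $\beta\ell$ to $\int\mathcal D$. There are only finitely many such intervals, so the construction covers $[t_0,\infty)$. By (b),
$$\int\Gamma\,dx\le2\alpha+2A(L_1)\beta=4\epsilon,$$
and hence $E^+\le E_0+4\epsilon$.

**Smoothing the junctions.** At each junction time, $y$ and $y_t$ are continuous together with all their spatial derivatives, while $y_{tt}$ and $T$ may jump. Let $0\le\chi(t)\le1$ be a cutoff equal to one near the junction and supported away from $0$ and from the other junctions. Let $\omega_h$ be an even nonnegative mollifier in time. Put
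$$(y^h,T^h)=(1-\chi)(y,T)+\chi\,\omega_h*(y,T).$$
Since $\operatorname{cof}F$ is continuous in time, the residual in (2) tends to zero uniformly as $h\to0$. It has mean zero, because $\int y\,dx$ is affine in $t$. Add $\mathcal R_{y^h}$ of this residual to $T^h$.

The function $\Gamma$ is convex in $T$, and $F$ and $v$ are continuous. So the bound on $E^+$ increases by $o(1)$. Choose $h$ at each junction so that this increase is at most $\epsilon$. ∎

## 6. Proofs of Theorems 2 and 3

**Theorem 2.** Proposition 8 gives a subsolution with $\bar E^+\le E_0+\varepsilon/2$ and $\bar E^+(0)=E_0$. Choose a continuous nondecreasing $e$ with $e(0)=E_0$, with $e>\bar E^+$ for $t>0$, and with $e=E_0+\varepsilon$ on $[\tau,\infty)$. Apply Proposition 6 in Case II. ∎

**Theorem 3.** As in [DS2, SW], we restart at a positive time. Take the subsolution and the function $e$ from the last proof. For $0\le s\le\varepsilon/4$, put
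$$e_s(t)=e(t)-s\min\{1,(t-2\tau)_+\}.$$
Proposition 6 gives global solutions with energies $e_s$ that all agree on $[0,\tau]$. Take their common position and velocity at time $\tau$ as new data. After a time shift, we have uncountably many distinct solutions from these data with nonincreasing energy. The one with $s=0$ conserves energy.

It remains to check convergence of the data. Let $\varepsilon=1/j$. The subsolution does not depend on $\tau$, so we may choose $\tau$, and the tolerance in Proposition 6, small enough that
$$\|y_0^j-y_0\|_\infty+\|\nabla y_0^j-\nabla y_0\|_1+\|v_0^j-v_0\|_1\le1/j .$$
The nonnegative energy densities then converge in measure, and their integrals $E_0+1/j$ converge to $E_0$. By Scheffé's lemma they converge in $L^1$. Hence $|v_0^j|^2$ and $W(\nabla y_0^j)$ are equi-integrable. This gives $v_0^j\to v_0$ in $L^2$ and $W(\nabla y_0^j)\to W(\nabla y_0)$ in $L^1$. ∎
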